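\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[Flows Coming Out of a Double Cone]{Symmetry and Classification of Mean Curvature Flows Coming Out of a Double Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every unit-regular cyclic Brakke flow coming out of a rotationally symmetric double cone is rotationally symmetric, with no assumption on entropy or smoothness. We then determine all such flows. In every dimension and for every cone there are exactly one, three or five of them up to scaling. In particular, at most two connected self-expanders are asymptotic to the cone.
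\end{abstract}

\maketitle

\section{Introduction}

A family of hypersurfaces in $\R^{n+1}$ moves by mean curvature flow (MCF) if its normal velocity is its mean curvature vector. Throughout, $n\ge2$. We write points as $X=(x,y)\in\R\times\R^n$ and put $r=|y|$. A rotationally symmetric double cone is a set
\begin{equation}\label{cone}
\cC_{A,B}=\{r=u_0(x)\},\qquad u_0(x)=\begin{cases}Ax&x\ge0,\\ -Bx&x\le0,\end{cases}
\end{equation}
with $A,B>0$. Its evolution need not be unique \cite{AIC}. The simplest evolutions have the form $\sqrt t\,\Sigma$, where $\Sigma$ is a self-expander, that is, $H_\Sigma=X^\perp/2$. There can also be evolutions that are not self-similar, and these can become singular. We therefore work with weak solutions. A \emph{flow out of a cone} $\cC$ is a unit-regular, cyclic, integral Brakke flow $\{\mu_t\}_{t\ge0}$ such that $\mu_t\to\mu_0=\cH^n\llcorner\cC$ as $t\to0$. This class contains the smooth flows and the flows obtained by elliptic regularization, and it is closed under limits.

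Our first result holds for all of these flows and all double cones.

\begin{thm}\label{main}
Every flow out of $\cC_{A,B}$ is invariant under the action of $O(n)$ on $y$, and is smooth away from the axis $\{y=0\}$ for $t>0$.
\end{thm}

The second result lists the flows. We say that a flow \emph{goes from $\Sigma$ to $\Sigma'$} if its time $t$ slice, dilated by $t^{-1/2}$, converges to $\Sigma$ as $t\to0$ and to $\Sigma'$ as $t\to\infty$. Let $\Sigma_0$ be the disconnected self-expander formed by the graphical evolutions of the two halves of the cone.

\begin{thm}\label{class}
Given $n\ge 2$ and $A,B>0$, there is $\tau_*\in(0,\infty)$ such that, up to parabolic rescaling, the flows out of $\cC_{\tau A,\tau B}$ are exactly the following.
\begin{enumerate}
\item For $\tau<\tau_*$ there is one flow, $\sqrt t\,\Sigma_0$.
\item For $\tau=\tau_*$ there are three. They are $\sqrt t\,\Sigma_0$, the flow $\sqrt t\,\Sigma_1$ of a smooth connected self-expander, and one flow going from $\Sigma_1$ to $\Sigma_0$.
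\item For $\tau>\tau_*$ there are five. They are $\sqrt t\,\Sigma_0$, the flows of two smooth connected self-expanders $\Sigma_1$ and $\Sigma_2$, with $\Sigma_1$ having the thinner neck, one flow going from $\Sigma_1$ to $\Sigma_0$, and one flow going from $\Sigma_1$ to $\Sigma_2$.
\end{enumerate}
The flow from $\Sigma_1$ to $\Sigma_2$ is smooth for $t>0$. The flow from $\Sigma_1$ to $\Sigma_0$ is smooth except at one positive time, when it pinches on the axis.
\end{thm}

\begin{rem}
Chen \cite{Chen1} expected that a double cone has only finitely many evolutions and no singular self-expander. Theorem \ref{class} confirms both statements in our class, the first up to scaling. The cyclic condition cannot be dropped from either theorem as stated, because there are self-expanders with a triple junction away from the axis \cite{Chen2}. We do not know whether all flows with triple junctions are rotationally symmetric. For a related open problem on soap films, see \cite{BM}. We also do not treat cones whose two halves lie on the same side of $\{x=0\}$.
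\end{rem}

The proof of Theorem \ref{main} also gives the following, which covers the cones of Simons type.

\begin{cor}\label{quadric}
Let $Q$ be a nondegenerate indefinite quadratic form on $\R^{n+1}$. Every flow out of $\{Q=0\}$ is invariant under all orthogonal maps that preserve $Q$.
\end{cor}

Rotational symmetry was proved for mean convex self-expanders by Fong--McGrath \cite{FM}, for weakly stable ones by Bernstein--Wang \cite{BW}, and for smooth flows by Chen \cite{Chen1}. The closest earlier result is in Chen's sequel \cite{Chen2}. It gives Theorem \ref{main}, and Corollary \ref{quadric} for cones with $O(p)\times O(q)$ symmetry, under two further hypotheses: the cone has entropy less than $2$, and the flow is smooth for a short time. Chen suggested there that the first hypothesis is redundant. For other rotationally symmetric cones the conclusion can fail, since Shao--Zou \cite{SZ} found self-expanders of unbounded genus asymptotic to one such cone in $\R^3$.

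For $A=B$, the critical angle and the two connected self-expanders were observed numerically by Angenent--Ilmanen--Chopp \cite{AIC}. The existence of at least two for wide cones is proved in \cite{Hel,BW}. To our knowledge the upper bound of two is new even for $A=B$ and $n=2$. Flow lines leaving an unstable self-expander are constructed in \cite{Chen2,BCW}, and \cite{Chen3} classifies the flows out of generic cones of small entropy in low dimensions. Theorem \ref{class} has no such restrictions and includes the degenerate cone $\tau=\tau_*$.

The proof has four steps. In Section \ref{sec:ent} we show that every double cone has entropy less than $2$. In Section \ref{sec:sym} we use the moving plane method without smoothness of Choi--Haslhofer--Hershkovits--White \cite{CHHW}, as \cite{Chen2} does, in a form that needs no regularity near the vertex. In Section \ref{sec:ode} we count self-expanders. The main point is that the map from a self-expander to its cone has only fold singularities, all opening towards wider cones. In Section \ref{sec:dyn} we count intersections, in the spirit of \cite{AAG}, to show that any two flows out of the same cone are ordered until one of them pinches. The classification follows from this.

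\section{Preliminaries}

\subsection{Notation and Brakke flows}
The Gaussian area and the entropy \cite{CM} of a hypersurface are
\[
F_{X_0,t}[\Sigma]=(4\pi t)^{-n/2}\int_\Sigma e^{-|X-X_0|^2/4t}\,d\cH^n,\qquad \lambda[\Sigma]=\sup_{X_0,t}F_{X_0,t}[\Sigma].
\]
We identify a Brakke flow with its spacetime support $\cM$ and write $\cM_t$ for the time slices of $\cM$. A point is \emph{regular} if the flow is smooth with multiplicity one in a spacetime neighborhood of it. A flow is \emph{unit-regular} if all points of Gaussian density one are regular. It is \emph{cyclic} if for almost every $t$ the mod $2$ flat chain of $\mu_t$ has no boundary. We use the following standard facts.

\begin{enumerate}
\item[(a)] By Huisken's monotonicity formula, entropy does not increase, and the Gaussian density of a flow out of $\cC$ satisfies $1\le\Theta(X,t)\le F_{X,t}[\cC]$ on $\cM\cap\{t>0\}$.
\item[(b)] Unit-regular cyclic integral flows with uniform area bounds subconverge to a flow of the same kind \cite{Ilm,Wcyc,SW}. The supports converge locally in the Hausdorff sense, and the convergence is smooth near regular points of the limit \cite{Wreg}.
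\item[(c)] Supports of integral Brakke flows are weak set flows \cite{Ilm}. Two weak set flows in $\R^{n+1}$, compact or not, that start a positive distance apart remain disjoint \cite{Wav}.
\item[(d)] Elliptic regularization \cite{Ilm,Wcyc} continues a smooth asymptotically conical flow for all time as a unit-regular cyclic integral flow.
\end{enumerate}

\subsection{The flow away from the vertex}
The next lemma is a well-known form of pseudolocality; compare \cite{Chen1,Chen2}.

\begin{lem}\label{ends}
Let $\cC$ have smooth embedded link. There are constants $R$ and $C_k$ such that every flow out of $\cC$ is regular in $\{|X|\ge R\sqrt t>0\}$, and is there the normal graph over $\cC$ of a function $v$ with $|\nabla^kv|\le C_k\,t\,|X|^{-1-k}$ for all $k\ge 0$.
\end{lem}

\begin{proof}
By scaling it suffices to work near $|X|=1$ for small $t$. There the Gaussian areas of $\cC$ at small scales are at most $1+\varepsilon$. By monotonicity and the local regularity theorem \cite{Wreg}, for a definite time the flow is a union of smooth normal graphs over $\cC$ with small gradient. The number of sheets is constant in time, and it is one because $\mu_t\to\mu_0$. The graph function solves a uniformly parabolic equation with smooth coefficients and zero initial data. Hence it is smooth up to $t=0$ with uniform bounds, and its spatial derivatives are $O(t)$.
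\end{proof}

The argument is local. It also applies to unit-regular cyclic flows whose initial hypersurfaces have uniformly bounded area ratios and converge smoothly to $\cC$ away from the origin. So every limit of such flows, and every limit of rescalings of a flow out of $\cC$, is a flow out of $\cC$.

\subsection{Maximum principles without smoothness}
A point is \emph{tame} if the time $-1$ slice of each tangent flow there is smooth with multiplicity one outside an $\cH^{n-1}$-null set.

\begin{thm}[Hopf lemma, {\cite[Theorem 1.13]{CHHW}}]\label{hopf}
Let $\cM^1,\cM^2$ be integral Brakke flows in a backward parabolic ball about $(0,0)$, and let $\mathbb H$ be an open halfspace with $0\in\partial\mathbb H$. Suppose that $(0,0)$ is a tame point of both flows, that $\partial\mathbb H$ is not a tangent flow of either at $(0,0)$, and that the regular parts of $\cM^1_t$ and $\cM^2_t$ are disjoint in $\mathbb H$ for $t<0$. Then $(0,0)$ is a smooth point of both flows, and their tangent planes there are distinct.
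\end{thm}

The next lemma is also known \cite{CHHW,Chen2}. We recall the proof.

\begin{lem}\label{tame}
Let $\cM$ be a unit-regular cyclic integral flow, and let $(X_0,t_0)\in\cM$ have density less than $2$.
\begin{enumerate}
\item The point $(X_0,t_0)$ is tame.
\item If another flow $\cM'$ passes through $(X_0,t_0)$ and is regular there, then $\cM$ and $\cM'$ meet at earlier times in every neighborhood of $(X_0,t_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\Sigma$ be the time $-1$ slice of a tangent flow. Its tangent cones are stationary, have density less than $2$, and have no boundary mod $2$ \cite{Wcyc}. If such a cone is invariant under $n-1$ independent translations, it consists of an even number of halfplanes, and at most three. So it is a plane of multiplicity one. By Allard's theorem and stratification, the singular set of $\Sigma$ has dimension at most $n-2$.

(2) Otherwise, for $t<t_0$, the flow $\cM$ is locally the sum of two Brakke flows, one on each side of $\cM'$. Their tangent flows are shrinkers lying in closed halfspaces bounded by the tangent plane of $\cM'$. Linear functions have Gaussian mean zero on a shrinker, so these shrinkers lie in that plane. The total multiplicity is one, so $\cM$ is regular at $(X_0,t_0)$. This contradicts the classical strong maximum principle.
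\end{proof}

\section{The Entropy of a Double Cone}\label{sec:ent}

\begin{prop}\label{entropy}
For each $L$ there is $\varepsilon>0$ such that $\lambda[\cC_{A,B}]\le2-\varepsilon$ whenever $A,B\le L$.
\end{prop}

\begin{proof}
By scaling and reflection it suffices to bound $F_{(h,y_0),1/2}$ with $h\ge0$. Put $\sigma=h^2/2$. Each half of the cone has the form $(x,r)=\rho(\sin\alpha,\cos\alpha)$, $\rho>0$, with $\alpha>0$ for one half and $\alpha<0$ for the other. Its Gaussian area is
\[
\int_0^\infty g(\rho\cos\alpha)\,e^{-(\rho\sin\alpha-h)^2/2}\,d\rho,
\]
where $g$ is the density of $|y_0+Y|$ and $Y$ is a standard Gaussian vector in $\R^n$. The noncentral chi density $g$ is a Poisson mixture of the probability densities $g_k(r)=c_kr^ke^{-r^2/2}$ with $k=n-1,n+1,\dots$. So it suffices to estimate, for $k\ge1$,
\[
f_k(\alpha)=\int_0^\infty g_k(\rho\cos\alpha)e^{-(\rho\sin\alpha-h)^2/2}d\rho=e^{-\sigma}\cos^k\alpha\int_0^\infty e^{h\rho\sin\alpha}g_k(\rho)\,d\rho .
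\]
For the half with $\alpha<0$ the second expression gives
\begin{equation}\label{lower}
f_k\le e^{-\sigma}\cos\alpha\le e^{-\sigma}L/\sqrt{1+L^2}.
\end{equation}
Now let $\alpha>0$.

Suppose first that $\sigma\ge3/4$. Since $(\log g_k)''\le-1$, we have $g_k(r)\le g_k(\sqrt k)e^{-(r-\sqrt k)^2/2}$. The first expression then gives $f_k\le\sqrt{2\pi}\,g_k(\sqrt k)=\lambda[\mathbb S^k]$. By Stone \cite{Stone}, $\lambda[\mathbb S^k]\le\lambda[\mathbb S^1]=\sqrt{2\pi/e}$. The two halves together contribute at most $\sqrt{2\pi/e}+e^{-3/4}<1.993$.

Suppose next that $\sigma\le3/4$. Put $s=\sin\alpha$. For $0<q<1$ we have $h\rho s\le\sigma/q+qs^2\rho^2/2$, and therefore
\[
f_k\le e^{\sigma(1/q-1)}\frac{(1-s^2)^{k/2}}{(1-qs^2)^{(k+1)/2}}\le e^{\sigma(1/q-1)}\frac{\sqrt{1-s^2}}{1-qs^2}\le\frac{e^{\sigma(1/q-1)}}{2\sqrt{q(1-q)}} .
\]
Take $q=(1+2\sigma)/(2+2\sigma)$ and use $e^z\le(2+z)/(2-z)$ for $0\le z<2$. This gives
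\[
f_k\le e^{\frac{\sigma}{1+2\sigma}}\frac{1+\sigma}{\sqrt{1+2\sigma}}\le\frac{2+5\sigma}{2+3\sigma}\Big(1+\frac{\sigma^2}{2+4\sigma}\Big)=1+\frac{\sigma(4+10\sigma+5\sigma^2)}{4+14\sigma+12\sigma^2}.
\]
On the other hand, $1-e^{-\sigma}\ge\sigma(2+\sigma)/(2+2\sigma+\sigma^2)$, and
\[
(2+\sigma)(4+14\sigma+12\sigma^2)-(4+10\sigma+5\sigma^2)(2+2\sigma+\sigma^2)=\sigma(4+4\sigma-8\sigma^2-5\sigma^3).
\]
The last factor is concave on $[0,3/4]$ and positive at both ends. Hence $f_k\le2-e^{-\sigma}$. Adding \eqref{lower}, the total is at most $2-e^{-3/4}(1-L/\sqrt{1+L^2})$.
\end{proof}

The constant $2$ is sharp, as one sees by letting $A,B\to\infty$. For quadrics we use Kane's argument \cite{Kane} for the Gaussian area of algebraic hypersurfaces.

\begin{lem}\label{kane}
If $Q$ is as in Corollary \ref{quadric}, then $F_{X_0,t}[\{Q=0\}]<2$ for all $X_0$ and $t>0$.
\end{lem}

\begin{proof}
Scale so that $t=1/2$, and let $Y,Z$ be independent standard Gaussian vectors in $\R^{n+1}$. At each $\theta$, the position and velocity of the ellipse $X_0+Y\cos\theta+Z\sin\theta$ are independent Gaussian vectors with identity covariance. By the Kac--Rice formula, the expected number of zeros of $Q$ on the ellipse is $2F_{X_0,1/2}$. Almost surely there are at most four zeros. Since $n+1\ge3$, the form $Q$ is definite on some $2$-plane. Large ellipses nearly parallel to that plane contain no zero, and they occur with positive probability.
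\end{proof}

\section{Rotational Symmetry}\label{sec:sym}

Fix a unit vector $e$ and write $X=z+\xi e$ with $z\perp e$.

\begin{prop}\label{reflect}
Let $\cC=\{Q=0\}$ with $Q=\xi^2-q(z)$, where $q$ is continuous, homogeneous of degree two, and positive somewhere. Assume that $Q$ is smooth with nonzero gradient near $\cC\setminus\{0\}$, and that $F_{X,t}[\cC]<2$ for all $X$ and $t>0$. Then every flow $\cM$ out of $\cC$ is symmetric about $\{\xi=0\}$. For $t>0$ it is regular and transverse to $e$ in $\{\xi\ne0\}$, and each line parallel to $e$ meets $\cM_t$ in at most two points.
\end{prop}

\begin{proof}
Call a point $(X,t)$ with $t>0$ \emph{bad} if one of the following holds:
\begin{enumerate}
\item[(i)] $X$ is the midpoint of two distinct points of $\cM_t$ on a line parallel to $e$;
\item[(ii)] $(X,t)$ is a singular point of $\cM$, or a regular point at which $e$ is tangent to $\cM_t$.
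\end{enumerate}
We will show that all bad points lie in $\{\xi=0\}$.

By Lemma \ref{ends}, outside a ball of radius $C\sqrt t$ we can write $\cM_t=\{Q=g\}$ with $|g|\le Ct$ and $|\nabla g|\le Ct/|X|$. To obtain $g$, extend $Q|_{\cM_t}$ constantly along the normals of $\cC$ and cut off in a conical neighborhood of $\cC$. In particular $|X|\le C(|z|+\sqrt t)$ on $\cM_t$. It follows that the bad set is closed in $\{t>0\}$, since a limit of points of type (i) whose pairs merge is of type (ii).

Let $|z|\ge C\sqrt t$. Two points of $\cM_t$ over $z$ satisfy $\xi_1^2-\xi_2^2=g(z,\xi_1)-g(z,\xi_2)$, so $|\xi_1+\xi_2|\le Ct/|z|$. A point of tangency satisfies $2\xi=\partial_\xi g$. Thus every bad point satisfies
\begin{equation}\label{bad}
|\xi|\le C\min\{\sqrt t,\ t/|z|\}.
\end{equation}

Fix $T$, and suppose that the supremum $s$ of $\xi$ over the bad points with $t\le T$ is positive. By \eqref{bad} it is attained, and there is an earliest time $t_0>0$ at which it is attained, say at $X_0$. Let $\cM^*$ be the reflection of $\cM$ in $\{\xi=s\}$. By the choice of $t_0$, the slices $\cM_t$ and $\cM_t^*$ are disjoint in $\mathbb H=\{\xi>s\}$ for $t<t_0$. All densities of both flows are less than $2$.

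If $(X_0,t_0)$ is of type (i), then $\cM_{t_0}$ and $\cM^*_{t_0}$ share a point of $\mathbb H$. That point is not bad, so $\cM$ is regular there. This contradicts Lemma \ref{tame}(2). If $(X_0,t_0)$ is of type (ii), then $\partial\mathbb H$ is not a tangent flow there, for otherwise the point would be regular with normal $e$. By Lemma \ref{tame}(1) and Theorem \ref{hopf}, the point is regular and its tangent plane differs from its mirror image. So $e$ is not tangent, again a contradiction. The same argument applies to $-e$, and the claim follows.

Three points on a line have distinct midpoints. So a line parallel to $e$ meets $\cM_t$ in at most two points, and if there are two they are mirror images. Suppose that some line meets $\cM_t$ in exactly one point and that $\xi\ne0$ there. The intersection is regular and transverse, so the same holds for nearby lines and times. For almost every time, the proper projection $X\mapsto z$ maps the flow to a top-dimensional mod $2$ cycle in $e^\perp$, whose multiplicity must be constant. It is odd near our line. It is even where $q(z)>0$ and $|z|$ is large, since there are two transverse intersections there. This is a contradiction. Hence $\cM_t$ is symmetric, and so is $\mu_t$, which has multiplicity one off the mirror.
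\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{quadric}]
For $\cC_{A,B}$ take $Q=|y|^2-u_0(x)^2$. By Proposition \ref{entropy}, Proposition \ref{reflect} applies to every $e$ orthogonal to the axis, and these reflections generate $O(n)$. For a quadratic form, Lemma \ref{kane} shows that Proposition \ref{reflect} applies to a multiple of $Q$ whenever $e$ is an eigenvector. These reflections generate the group of orthogonal maps preserving $Q$.
\end{proof}

This proof works equally well for flows defined on a bounded time interval.

From now on $m=n-1$. Proposition \ref{reflect} shows that each slice $\cM_t\cap\{x=\text{const}\}$ is a round sphere, a point of the axis, or empty. Let $u(x,t)$ be its radius, with $u=0$ in the last two cases. We call $u$ the \emph{profile} of the flow. Since $\cM$ is closed, and is regular and transverse to the radial direction off the axis, $u$ is continuous. It satisfies
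\begin{equation}\label{pde}
u_t=\frac{u_{xx}}{1+u_x^2}-\frac mu\quad\text{on }\{u>0,\ t>0\},\qquad |u-u_0|\le C\min\{\sqrt t,\ t/|x|\},
\end{equation}
where the estimate comes from Lemma \ref{ends}. The axis is $\mu_t$-null by the entropy bound, so $u$ determines the flow.

\section{Connected Self-expanders}\label{sec:ode}

\subsection{The profile equation}
A positive profile $\sqrt t\,U(x/\sqrt t)$ solves \eqref{pde} when
\begin{equation}\label{ode}
U''=(1+U'^2)\Big(\frac mU+\frac{U-xU'}2\Big).
\end{equation}
The graph $r=U(x)$ is then a geodesic of the metric $w^2(dx^2+dr^2)$, where $w=r^me^{(x^2+r^2)/4}$. We write $\theta=\arctan U'$.

\begin{lem}\label{asym}
Every solution of \eqref{ode} with $U(0)>0$ is defined and positive on $\R$. It has exactly one critical point $x_0$, where it takes its minimum $c$, and
\begin{equation}\label{neck}
|x_0|\le\frac{\pi}{2\sqrt{2m}},\qquad -xU'\le\frac1{\sqrt{2m}}\quad\text{on }\R.
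\end{equation}
The slopes $A=\lim_{x\to\infty}U/x$ and $B=\lim_{x\to-\infty}U/|x|$ are positive. They are smooth functions of $(U(0),U'(0))$ with $dA\neq0$ and $dB\ne0$. Locally uniformly in the initial data, $xU'-U$ and $U-u_0$ are $O(1/|x|)$. If $\chi$ is a derivative of $U$ of any order with respect to parameters, then $x\chi'-\chi$ is bounded, and $\chi/|x|$ tends to the corresponding derivative of $A$ or $B$.
\end{lem}

\begin{proof}
Every critical point is a strict minimum, so there is at most one. By symmetry we consider $x\ge0$. While $U'\le0$, we have $\theta'\ge m/U+U/2\ge\sqrt{2m}$, and $(\log(U^m\cos\theta))'=U'(xU'-U)/2\ge0$. So $U$ stays away from zero, and
\[
\sqrt{2m}\,x\le\pi/2-|\theta|\le\cot|\theta|.
\]
This gives the existence of $x_0$ and \eqref{neck}.

Let $x_1=\max\{0,x_0\}$, $a=U/x$ and $h=xU'-U$. Then $U$ increases on $[x_1,\infty)$, and
\[
a'=h/x^2,\qquad h'=x(1+U'^2)(m/U-h/2).
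\]
Hence $-U(x_1)\le h\le2m/U(x_1)$. So the solution is global, $a$ converges to some $A$, and $U-Ax=-x\int_x^\infty h\,s^{-2}ds\le U(x_1)$. Since $U>U(x_1)$ beyond $x_1$, we get $A>0$. The barriers $\pm C/x$ now give $h=O(1/x)$, and then $U-Ax=O(1/x)$.

Write the second equation as $h'=xG(a,h,1/x)$, using $U'=a+h/x$. For large $x$, locally uniformly in the data, all derivatives of $G$ are bounded and $G_h\le-1/4$. A parameter derivative $(\dot a,\dot h)$ of any order satisfies
\[
\dot a'=\dot h/x^2,\qquad \dot h'=x(G_h\dot h+G_a\dot a+\mathcal R),
\]
where $\mathcal R$ involves only derivatives of lower order and vanishes for first derivatives. For large $x_2$ and $x\ge x_2$ it follows that $|\dot h(x)|\le|\dot h(x_2)|+C\sup_{[x_2,x]}(|\dot a|+|\mathcal R|)$. By Gronwall's inequality and induction, $\dot a$ and $\dot h$ are bounded and $\dot a$ converges locally uniformly in the data. Finally, the first variation with $(\dot a,\dot h)=(1,0)$ at a sufficiently large $x_2$ has $\dot a(\infty)\ne0$. Thus $dA\neq0$.
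\end{proof}

We call the graphs over $x\ge x_0$ and $x\le x_0$ the right and left \emph{branches}, and mark them by $+$ and $-$. Each is parametrized by $r\ge c$. Put $E=w\cos\theta$.

\begin{lem}\label{branches}
If $x_0\ge0$, then $E_+(r)\ge E_-(r)$ for all $r\geq c$. If $A=B$, then $U$ is even.
\end{lem}

\begin{proof}
If $x_0=0$, then $U$ is even. Let $x_0>0$. On the two branches put $z_\pm=\pm x$ and $\vartheta_\pm=|\theta|$. Both pairs solve
\[
\frac{dz}{dr}=\cot\vartheta,\qquad\frac{d\vartheta}{dr}=\Big(\frac mr+\frac r2\Big)\cot\vartheta-\frac z2 .
\]
Since $d(U'^2)/dr=2U''$ and $U'''(x_0)=-x_0U''(x_0)/2<0$, we have $\vartheta_+<\vartheta_-$ for $r$ slightly larger than $c$. While this holds, $z_+-z_-$ increases from $2x_0$. At a first zero of $\vartheta_+-\vartheta_-$ its derivative would be $-(z_+-z_-)/2<0$, which is impossible. So $\vartheta_+<\vartheta_-$ and $z_+-z_->2x_0$ for all $r>c$. Also $z_++z_->0$, so $z_+>|z_-|$ and $E_+\ge E_-$. If $A=B$, then $z_+-z_-\to0$ by Lemma \ref{asym}. This excludes $x_0>0$, and by symmetry $x_0<0$.
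\end{proof}

\subsection{Jacobi fields}
With $P=w\cos^3\theta$, the linearization of \eqref{ode} is
\begin{equation}\label{jac}
\mathcal L\psi:=(P\psi')'+\Big(\frac m{U^2}-\frac12\Big)E\psi=0 .
\end{equation}
We call its solutions Jacobi fields, and write $\dot A(\psi)$ and $\dot B(\psi)$ for the limits of $\psi/|x|$ at $+\infty$ and $-\infty$. Choose a Jacobi field $\phi$ with $\dot A(\phi)=1$. If $\dot A(\psi)=0$, then for large $x$
\[
\psi=b_+\,\phi\int_x^\infty\frac{ds}{P\phi^2}
\]
with a constant $b_+$. The integral is $O(1/(xw))$. Hence, as $x\to\infty$,
\begin{equation}\label{wron}
|\psi|+|\psi'|=O(1/w),\qquad P(\psi\chi'-\psi'\chi)\to b_+\lim\chi/x
\end{equation}
for any function $\chi$ with $x\chi'-\chi$ bounded. If $\dot B(\psi)=0$, the same holds as $x\to-\infty$ with limit $-b_-\lim\chi/|x|$. When $\psi\not\equiv0$, the constant $b_\pm$ is nonzero and has the sign of $\psi$ near $\pm\infty$.

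We say that $U$ is \emph{degenerate} if it has a Jacobi field $\psi\not\equiv0$ with $\dot A(\psi)=\dot B(\psi)=0$.

\begin{lem}\label{sign}
Let $\psi\not\equiv0$ be a Jacobi field. If $\dot A(\psi)=\dot B(\psi)=0$, then $\psi$ has no zero. If $\psi(x_0)=0$, then $\dot A(\psi)\dot B(\psi)<0$.
\end{lem}

\begin{proof}
Both claims follow from this statement and its mirror image: if $\psi(x_1)=0<\psi'(x_1)$ for some $x_1\ge x_0$, then $\dot A(\psi)>0$. Differentiating \eqref{ode} shows that $p=U'$ satisfies $\mathcal Lp=-Ep/2$. So $Z=P(p\psi'-p'\psi)$ satisfies $Z(x_1)\ge0$ and $Z'=Ep\psi/2$. Therefore $\psi/p$ and $Z$ are positive and increasing on $(x_1,\infty)$, and $\dot A(\psi)\ge0$. The function $xp'-p$ is bounded by Lemma \ref{asym}. If $\dot A(\psi)=0$, then \eqref{wron} with $\chi=p$ gives $Z\to0$, a contradiction.
\end{proof}

\subsection{Degenerate self-expanders are folds}
Let $s$ be Euclidean arclength on the graph, let $\nu=(-\sin\theta,\cos\theta)$, and let $\kappa=\theta_s=\partial_\nu\log w$ be the curvature. The count of self-expanders rests on the following inequality.

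\begin{lem}\label{key}
If $c<\sqrt m$, there is a constant $\ell\ge0$ such that on the whole graph
\begin{equation}\label{keyineq}
\frac{m\cos\theta}{r^3}+(\kappa-\ell w)\Big(\frac m{r^2}-1\Big)\ge0 .
\end{equation}
\end{lem}

\begin{proof}
We may assume that $x_0\ge0$. Put $\Lambda=\kappa w$, $S=r\Lambda+E$ and $E_0=E(x_0)$. The equation gives
\begin{equation}\label{ids}
r\Lambda=E\Big(m+\frac{r^2}2-\frac{rxU'}2\Big),\quad E_s=\frac{xw}2,\quad\Lambda_s=-\frac{mE}{r^2}r_s,\quad S_s=\frac E4(x^2+r^2)_s .
\end{equation}
With $\delta=|r^2-m|$, the inequality \eqref{keyineq} is equivalent to
\begin{equation}\label{two}
\Lambda-\frac{mE}{r\delta}\le\ell w^2\ \text{ for }r^2>m,\qquad\Lambda+\frac{mE}{r\delta}\ge\ell w^2\ \text{ for }r^2<m .
\end{equation}
By \eqref{ids} and Lemma \ref{branches}, $\Lambda$ decreases in $r$ on each branch and $\Lambda_+\le\Lambda_-$. We set
\[
\Lambda_*=\max\{0,\Lambda_-(\sqrt m)\},\qquad\ell=\frac{\Lambda_*}{3\,w(0,\sqrt m)^2},
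\]
so that $\ell w^2=\frac13\Lambda_*(r^2/m)^me^{(r^2-m)/2}e^{x^2/2}$.

\emph{Step 1: upper bounds for $\Lambda$.} By \eqref{neck} and \eqref{ids},
\begin{equation}\label{N}
r\Lambda\le EN(r),\qquad N(r):=m+\frac{r^2}2+\frac r{2\sqrt{2m}}\le1.86\max\{m,r^2\}.
\end{equation}
On either branch, as long as $\Lambda>0$,
\[
\frac d{dr}\log(r\Lambda)=\frac1r-\frac{mE}{r^2\Lambda}\le\frac{N-m}{rN}\le\frac{N'}N .
\]
Hence $r\Lambda\le E_0N(r)$, and in particular $\Lambda_*\le1.86\sqrt m\,E_0$.

\emph{Step 2: the region $r^2>m$.} We may assume that $\Lambda>0$ at the point considered. Then $\Lambda\le\Lambda_*$, and $E\ge\Lambda/(2r)$ by \eqref{N}. Put $\zeta=\delta(1+\delta)$. Since $r^2/m\le1+\delta$,
\[
\Lambda-\frac{mE}{r\delta}\le\Lambda\Big(1-\frac1{2\zeta}\Big),\qquad\ell w^2\ge\frac{\Lambda_*}3(1+\delta)\Big(1+\frac\delta2\Big)=\frac{\Lambda_*}3\Big(1+\delta+\frac\zeta2\Big).
\]
It suffices to check that $\delta+\zeta/2+3/(2\zeta)\ge2$. For $\delta\ge1/3$ the left side is at least $1/3+\sqrt3$. For $\delta\le1/3$ its last term exceeds $3$.

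\emph{Step 3: if $r^2\le m$, then $|x-x_0|<1$.} On either branch let $\xi=|x-x_0|$, $p=|U'|$ and $q=Up=d(U^2/2)/d\xi$. With $z=\pm x\le x_0+\xi$,
\[
\frac{dq}{d\xi}=p^2+(1+p^2)\Big(m+\frac{U^2}2-\frac{zq}2\Big).
\]
So $q>m\xi$ for small $\xi>0$. Suppose that equality first occurs at some $\xi\le1$. There $U^2\ge m\xi^2$, so the last bracket is at least $m(1-x_0\xi/2)>0$. Since $p^2+U^2/2\ge\sqrt2\,q$ and $z\le1+\pi/(2\sqrt2)<2\sqrt2$, we get $dq/d\xi>m$, a contradiction. Thus $U^2>m$ at $\xi=1$, which proves the claim.

\emph{Step 4: the region $r^2<m$.} By Step 3 and \eqref{neck} we have $|x|<2.111$, so $e^{x^2/2}<9.3$. Also $(r^2/m)^m\le e^{-\delta}$. Hence
\begin{equation}\label{upper}
\ell w^2\le3.1\,\Lambda_*e^{-3\delta/2}.
\end{equation}
Let $\Psi=\Lambda+mE/(r\delta)=S/r+Er/\delta$. By \eqref{ids}, $S>0$ on $[0,x_0]$ and $S$ increases as we move away from this interval. So $\Psi>0$, which settles the case $\Lambda_*=0$. Suppose that $\Lambda_*>0$. On the left branch $\Lambda\ge\Lambda_*$, and \eqref{N} gives $\Psi\ge\Lambda_*(1+1/(1.86\,\delta))$. On the right branch $E\ge E_0$ and $S\ge(m+1)E_0$, so
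\[
\Psi\ge\frac{E_0}r\Big(m+1+\frac{m-\delta}\delta\Big)\ge\sqrt m\,E_0\Big(1+\frac1\delta\Big).
\]
By Step 1, $\Psi\ge\Lambda_*(1+1/\delta)/1.86$ on both branches. By convexity, $e^{3\delta/2}\ge2(1+3\delta/2-\log2)\ge0.6+3\delta$. Therefore
\[
(1+1/\delta)e^{3\delta/2}\ge3.6+2\sqrt{1.8}>6>1.86\cdot3.1 .
\]
Together with \eqref{upper}, this completes the proof of \eqref{two}.
\end{proof}

\begin{prop}\label{fold}
Let $U$ be degenerate, with Jacobi field $\psi>0$ and constants $b_\pm>0$ as in \eqref{wron}. Then $b_+\dot A(\phi)+b_-\dot B(\phi)=0$ for every Jacobi field $\phi$. If $U_\eta$ is a smooth family of solutions with $U_0=U$ and $\partial_\eta U_\eta|_{\eta=0}=\psi$, then its slopes satisfy
\[
b_+A''(0)+b_-B''(0)>0 .
\]
\end{prop}

\begin{proof}
The first claim follows from \eqref{wron}, because the Wronskian of two Jacobi fields is constant.

The metric $w^2(dx^2+dr^2)$ has Gauss curvature $K=w^{-2}(m/r^2-1)$. Let $d\sigma=w\,ds$ be its arclength. The normal speed of the family of geodesics in this metric is $J=E\,\partial_\eta U_\eta$, and $J_{\sigma\sigma}+KJ=0$. Let
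\[
D=\partial_\eta-(\partial_\eta U_\eta)\sin\theta\cos\theta\,\partial_x
\]
be the derivative along the orthogonal trajectories of the family. It commutes with $\partial_\sigma$, because the curves are geodesics. Also $DK=w^{-1}J\,\partial_\nu K$. Applying $D$ to the Jacobi equation gives
\[
\big(J\,(DJ)_\sigma-J_\sigma\,DJ\big)_s=-J^3\,\partial_\nu K .
\]
At $\eta=0$ we have $DJ=E\chi+\mathcal R$, where $\chi=\partial_\eta^2U_\eta$. The term $\mathcal R$ and its $x$-derivative are quadratic forms in $(\psi,\psi')$ whose coefficients are bounded by $w$ times a polynomial in $|x|$. By the decay in \eqref{wron}, as $|x|\to\infty$,
\[
J(DJ)_\sigma-J_\sigma DJ=P(\psi\chi'-\psi'\chi)+o(1).
\]
Integrating, and using Lemma \ref{asym} and \eqref{wron}, we obtain
\begin{equation}\label{cubic}
b_+A''(0)+b_-B''(0)=2\int\frac{J^3}{w^2}\Big[\frac{m\cos\theta}{r^3}+\kappa\Big(\frac m{r^2}-1\Big)\Big]ds .
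\end{equation}
Next, multiply the Jacobi equation $(J_s/w)_s+(m/r^2-1)J/w=0$ by $J^2$ and integrate by parts:
\begin{equation}\label{pos}
\int\frac{J^3}w\Big(\frac m{r^2}-1\Big)ds=2\int\frac{JJ_s^2}w\,ds>0 .
\end{equation}
In particular $c<\sqrt m$, so Lemma \ref{key} applies. The right side of \eqref{cubic} is $2\ell$ times \eqref{pos}, plus the integral of $2J^3/w^2$ times the left side of \eqref{keyineq}. The latter is nonnegative, and it is positive where $r^2=m$.
\end{proof}

\subsection{Counting}

\begin{prop}\label{count}
Fix $A,B>0$. The solutions of \eqref{ode} with slopes of the form $(\tau A,\tau B)$ make up one smooth curve $c\mapsto U^c$, parametrized by the minimum $c$. Along it, $\tau(c)$ strictly decreases from $\infty$ to a value $\tau_*>0$, and then strictly increases to $\infty$.
\end{prop}

\begin{proof}
Let $\Phi:(0,\infty)\times\R\to(0,\infty)^2$ send $(U(0),U'(0))$ to the pair of slopes. We first show that $\Phi^{-1}((0,L]^2)$ is compact. Take a sequence $U_i$ in this set. Each $U_i$ generates a flow out of its cone. By comparison with shrinking spheres, the self-expander lies within distance $\sqrt{2n}$ of the cone, so $U_i(0)$ is bounded above. If the minima $c_i$ tended to zero, then dilating by $1/c_i$ about the center of the neck would give a catenoid in the limit. The catenoid has density $2$ at infinity, so this contradicts Proposition \ref{entropy}. Hence $U_i\ge c_0>0$. If $|U_i'(0)|\to\infty$, the graphs would subconverge to the geodesic $\{x=0\}$, which enters $\{r<c_0\}$. So $U_i'(0)$ is bounded, and compactness follows. In particular $\Phi$ is proper, and there are no solutions with both slopes small.

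Let $\mathcal N$ denote the number of solutions with given slopes, degenerate ones being counted twice. Consider a line in the plane of slopes, parametrized linearly by $\tau$, whose direction has nonnegative components. The critical points of $\Phi$ are the degenerate solutions. At such a point $d\Phi$ has rank one, and its image is $\{b_+\dot A+b_-\dot B=0\}$, which is transverse to the line. So the preimage $\Gamma$ of the line is a smooth $1$-manifold. The function $\tau$ is proper on $\Gamma$, and its critical points are the degenerate solutions. By Proposition \ref{fold} they are all nondegenerate minima. Hence $\mathcal N$ is nondecreasing in $\tau$, and it jumps exactly at the critical values.

On the diagonal, Lemma \ref{branches} shows that $\Gamma$ is the connected curve $\{U'(0)=0\}$. The function $\tau$ tends to $\infty$ at both ends and has only minima as critical points, so it has exactly one. Thus $\mathcal N\le2$ on the diagonal, with equality far out. By monotonicity, $\mathcal N\le2$ everywhere, and $\mathcal N=2$ when both slopes are large.

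On the ray $(\tau A,\tau B)$, therefore, $\mathcal N$ jumps exactly once, from $0$ to $2$, at some $\tau_*>0$. So $\Gamma$ consists of two arcs over $\tau>\tau_*$, joined at one degenerate solution. If $\psi\not\equiv0$ is tangent to $\Gamma$, then $\dot A(\psi)\dot B(\psi)\ge0$. The derivative of $c$ in the direction $\psi$ is $\psi(x_0)$, which is nonzero by Lemma \ref{sign}. So $c$ is a global parameter on $\Gamma$.
\end{proof}

\section{Classification of Flows}\label{sec:dyn}

Fix a double cone $\cC$. For a flow out of $\cC$ with profile $u$, define the \emph{pinching time}
\[
t_*=\inf\{t>0:\min u(\cdot,t)=0\}\in[0,\infty].
\]

\subsection{Ordering before the pinching time}

\begin{lem}\label{order}
Let $u,v$ be profiles of flows out of $\cC$ that are positive on $\R\times(0,T)$. Then on this set $u\equiv v$, or $u>v$, or $u<v$. Moreover, for $0<t<T$ the function $u(\cdot,t)$ is first nonincreasing and then nondecreasing.
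\end{lem}

\begin{proof}
For $h>0$ let $d_h(x,t)=u(x,t)-v(x+h,t)$. At $t=0$ this function has a single zero. The zero is simple and lies in $(-h,0)$, where both terms are smooth up to $t=0$. By \eqref{pde}, $d_h$ converges uniformly to its initial value, and it tends to positive and negative constants as $x\to-\infty$ and $x\to+\infty$, respectively, uniformly for bounded $t$. So $d_h(\cdot,t)$ has exactly one zero for small $t$. It solves a linear parabolic equation, so the number of its zeros does not increase \cite{Ang}. Thus for every $t<T$ it is positive to the left of its zero and negative to the right.

Letting $h\to0$, we see that $u-v$ cannot be negative at one point and positive at a point further to the right. Exchanging $u$ and $v$, we find that $u-v$ does not change sign at any fixed time. On compact subintervals of $(0,T)$, the function $u-v$ solves a linear parabolic equation with bounded coefficients and decays at infinity. So a weak sign at any time $t_1>0$ persists at later times. If $u-v$ vanishes at some $(x,t_0)$, the strong maximum principle gives $u\equiv v$ on $[t_1,t_0]$ for every $t_1<t_0$, and then also for later times.

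For the last statement take $v=u$ and let $h\to0$ in $d_h/h$.
\end{proof}

\subsection{The flow after the pinching time}

\begin{lem}\label{gap}
If $u(x_1,t_1)=0$ with $t_1>0$, then $\Pi=\{x=x_1\}$ is disjoint from $\cM_t$ for all $t>t_1$.
\end{lem}

\begin{proof}
By avoidance it suffices to treat $t$ close to $t_1$. Let $X_1=(x_1,0)$. By continuity of $u$, the set $\Pi\cap\cM_t$ lies near $X_1$ for such $t$. If $(X_1,t_1)\notin\cM$, we are done. If the point is regular, then near $X_1$ the hypersurface $\cM_{t_1}$ is a radial graph over $\Pi$ that meets $\Pi$ only at $X_1$. It lies on one side of $\Pi$, and the strong maximum principle applies.

Suppose that the point is singular, and let $\Sigma$ be the time $-1$ slice of a tangent flow. It is $O(n)$-invariant and its singular set has dimension at most $n-2$, so it is regular off the axis. For the same reason its tangent cones on the axis are unions of round minimal cones. They are therefore flat, and they have multiplicity one. So $\Sigma$ is a smooth embedded rotationally symmetric shrinker, and it is connected because any two shrinkers intersect. By Kleene--M{\o}ller \cite{KM}, such a shrinker is a plane, a round sphere, the round cylinder, or an embedded $\mathbb S^1\times\mathbb S^{n-1}$. The plane is excluded by unit-regularity. The last case is excluded because $\cM_t$ is a graph over the axis. So in $\{t\ge0\}$ every tangent flow is supported in $\{r=0,\ t=0\}$.

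Now suppose that $\Pi$ meets $\cM_{t_i}$ at radius $r_i$ for some times $t_i\downarrow t_1$. Rescale about $(X_1,t_1)$ by the inverse of $\max\{r_i,\sqrt{t_i-t_1}\}$. In the limit we find a point of a tangent flow with $t\ge0$ and $\max\{r,\sqrt t\}=1$, a contradiction.
\end{proof}

\begin{lem}\label{after}
If $t_*<\infty$, then for $t>t_*$ the flow consists of two disjoint smooth entire graphs over $\{x=0\}$, and it is determined by $u(\cdot,t_*)$. In particular, $\sqrt t\,\Sigma_0$ is the only flow with $t_*=0$.
\end{lem}

\begin{proof}
Suppose that $t_*>0$. By Lemma \ref{order}, $u(\cdot,t_*)$ vanishes exactly on an interval $[a,b]$, possibly a point, and is monotone on each side of it. The monotonicity is strict, because solutions of \eqref{pde} are analytic in $x$ where they are positive. By Lemma \ref{gap}, $\cM_t$ misses the slab $\{a\le x\le b\}$ for $t>t_*$.

The same holds for $t_*=0$, with $a=b=0$. Indeed, $u$ then has zeros $(x_i,t_i)$ with $t_i\downarrow0$, and $x_i\to0$ by \eqref{pde}. Lemma \ref{gap} and continuity give $u(0,t)=0$ for all $t>0$, and we apply Lemma \ref{gap} once more.

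So for $t>t_*$ the flow splits into two parts. The part $\cM^+$ in $\{x>b\}$ starts from $G=\cM_{t_*}\cap\{x\ge b\}$, which is the graph of a continuous function of $y\in\R^n$. Let $G_t$ be the smooth graphical flow starting from $G$ \cite{EH}. Continuous data can be reached by approximation, since the interior gradient estimate depends only on the height. As $G$ is conical at infinity, it has positive distance from each of its nontrivial translates along the axis. By avoidance, $\cM^+_t$ misses the corresponding translates of $G_t$, so $\cM_t^+\subset G_t$. Off the axis, $\cM^+_t$ is nonempty, open and closed in $G_t$. Hence $\cM_t^+=G_t$. The other part is treated in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{class}}
By Proposition \ref{count}, the cone $\cC=\cC_{\tau A,\tau B}$ has no, one or two self-expanders with positive profile, according as $\tau<\tau_*$, $\tau=\tau_*$ or $\tau>\tau_*$. When they exist, call them $\Sigma_1,\Sigma_2$, with minima $c_1<c_2$. For a flow out of $\cC$ put
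\[
f(t)=t^{-1/2}\min u(\cdot,t).
\]
This function is continuous and bounded. It is positive for $0<t<t_*$ and zero afterwards. If flows converge, then their functions $f$ converge pointwise. This follows from the convergence of supports, together with smooth convergence off the axis. Lemmas \ref{order} and \ref{after} give the following principle.
\begin{enumerate}
\item[$(\star)$] If two flows satisfy $f(t)=\tilde f(\tilde t)>0$, then they coincide after the parabolic rescaling that takes $t$ to $\tilde t$.
\end{enumerate}

\emph{There are no other flows.} By Lemma \ref{after} we may assume that $t_*>0$. Suppose first that $f$ is not injective on $(0,t_*)$. By $(\star)$ the flow is invariant under some nontrivial rescaling, so $t_*=\infty$ and $f$ is periodic in $\log t$. For any $\rho>0$, the function $f(\rho t)-f(t)$ has mean zero over a period, so it vanishes somewhere. By $(\star)$ the flow is invariant under all rescalings. It is therefore $\sqrt t\,\Sigma_1$ or $\sqrt t\,\Sigma_2$.

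Otherwise $f$ is strictly monotone on $(0,t_*)$. Its image is an open interval $I$, which contains no $c_j$ by $(\star)$. Any limit of blow-ups at the spacetime origin is a flow out of $\cC$ with constant $f$. If this constant were zero, the limit would be $\sqrt t\,\Sigma_0$. That flow misses $\{x=0\}$, so $u(0,t)$ would vanish for some small $t$, contradicting $t_*>0$. Hence the limit is $\sqrt t\,\Sigma_j$ for some $j$, and $f(0^+)=c_j$. If $t_*=\infty$, the same reasoning applies to blow-downs. If $t_*<\infty$, then $f(t_*)=0$ and the blow-down is $\sqrt t\,\Sigma_0$. So there are only two possibilities:
\begin{itemize}
\item $I=(0,c_1)$. The flow goes from $\Sigma_1$ to $\Sigma_0$, and it is smooth except at the finite time $t_*$.
\item $I=(c_1,c_2)$. The flow is smooth, and it connects $\Sigma_1$ and $\Sigma_2$ in one direction or the other.
\end{itemize}
By $(\star)$, each possibility is realized by at most one flow up to rescaling.

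\emph{Existence and direction.} We perturb $\Sigma_1$ and rescale at a first exit time; for related constructions see \cite{Chen2,BCW}. Fix $c$ in one of the two intervals above, and let $\varepsilon\ne0$ be small with the sign of $c-c_1$. Let $u^\varepsilon$ solve the equation in \eqref{pde} for $t\ge1$, with $u^\varepsilon(\cdot,1)=U^{c_1}+\varepsilon$. It stays smooth while its minimum is positive, because $u^\varepsilon_x$ solves a linear equation whose zeroth order coefficient is $m/(u^\varepsilon)^2$. Continue it for all time as in (d), and define $f^\varepsilon$ as before while it is smooth.

Choose $c'$ between $c_1$ and $c$, very close to $c_1$. By Proposition \ref{count}, $U^{c'}$ has a wider cone than $\cC$ if $c<c_1$, and a narrower cone if $c>c_1$. By the locally uniform asymptotics in Lemma \ref{asym}, we then have $U^{c_1}+\varepsilon\le U^{c'}$ in the first case and $U^{c_1}+\varepsilon\ge U^{c'}$ in the second. The comparison principle gives $f^\varepsilon\le c'$ or $f^\varepsilon\ge c'$, respectively.

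It follows that $f^\varepsilon$ reaches $c$. Otherwise it would stay between $c'$ and $c$ for all time. A blow-down would then be a flow out of $\cC$ whose function $f$ takes values in a compact subinterval of $(0,c_1)$ or $(c_1,c_2)$. We have shown that there is no such flow.

Let $t_\varepsilon$ be the first time at which $f^\varepsilon=c$. By continuous dependence on the data, $t_\varepsilon\to\infty$ as $\varepsilon\to0$. Rescale so that $t_\varepsilon$ becomes $1$, and pass to a subsequential limit. This is a flow out of $\cC$ with $f(1)=c$, so it realizes the interval containing $c$. In the case $c>c_1$ it satisfies $f\le c$ for $t\le1$. Hence $f$ is increasing, and the flow goes from $\Sigma_1$ to $\Sigma_2$. \qed

\begin{thebibliography}{99}

\bibitem{AAG} S. Altschuler, S. Angenent and Y. Giga, \emph{Mean curvature flow through singularities for surfaces of rotation}, J. Geom. Anal. 5 (1995).

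\bibitem{Ang} S. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988).

\bibitem{AIC} S. Angenent, T. Ilmanen and D. Chopp, \emph{A computed example of nonuniqueness of mean curvature flow in $\R^3$}, Comm. Partial Differential Equations 20 (1995).

\bibitem{BCW} J. Bernstein, L. Chen and L. Wang, \emph{Existence of monotone Morse flow lines of the expander functional}, arXiv:2404.08541.

\bibitem{BM} J. Bernstein and F. Maggi, \emph{Symmetry and rigidity of minimal surfaces with Plateau-like singularities}, arXiv:2003.01784.

\bibitem{BW} J. Bernstein and L. Wang, \emph{An integer degree for asymptotically conical self-expanders}, arXiv:1807.06494.

\bibitem{Chen1} L. Chen, \emph{Rotational symmetry of solutions of mean curvature flow coming out of a double cone}, arXiv:2101.09801.

\bibitem{Chen2} L. Chen, \emph{Rotational symmetry of solutions of mean curvature flow coming out of a double cone II}, arXiv:2201.11179.

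\bibitem{Chen3} L. Chen, \emph{On the existence and uniqueness of ancient rescaled mean curvature flows}, arXiv:2212.10798.

\bibitem{CHHW} K. Choi, R. Haslhofer, O. Hershkovits and B. White, \emph{Ancient asymptotically cylindrical flows and applications}, Invent. Math. 229 (2022); arXiv:1910.00639.

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).

\bibitem{EH} K. Ecker and G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991).

\bibitem{FM} F. T.-H. Fong and P. McGrath, \emph{Rotational symmetry of asymptotically conical mean curvature flow self-expanders}, arXiv:1609.02105.

\bibitem{Hel} S. Helmensdorfer, \emph{A model for the behaviour of fluid droplets based on mean curvature flow}, arXiv:1102.3546.

\bibitem{Ilm} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).

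\bibitem{Kane} D. M. Kane, \emph{The Gaussian surface area and noise sensitivity of degree-$d$ polynomial threshold functions}, Comput. Complexity 20 (2011).

\bibitem{KM} S. Kleene and N. M. M{\o}ller, \emph{Self-shrinkers with a rotational symmetry}, Trans. Amer. Math. Soc. 366 (2014).

\bibitem{SW} F. Schulze and B. White, \emph{A local regularity theorem for mean curvature flow with triple edges}, J. Reine Angew. Math. 758 (2020).

\bibitem{SZ} G. Shao and J. Zou, \emph{Self-expanders of positive genus}, arXiv:2507.19428.

\bibitem{Stone} A. Stone, \emph{A density function and the structure of singularities of the mean curvature flow}, Calc. Var. Partial Differential Equations 2 (1994).

\bibitem{Wreg} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).

\bibitem{Wcyc} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009).

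\bibitem{Wav} B. White, \emph{The avoidance principle for noncompact hypersurfaces moving by mean curvature flow}, Calc. Var. Partial Differential Equations 63 (2024).

\end{thebibliography}

\end{document}
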